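\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{define}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}

\title{Higher Convexity and Optimal Second Moment Estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $k$ there is an $s$ such that the equation
$$a_1+\dots+a_k=a_1'+\dots+a_k'$$
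has at most $N^k(\log N)^{O_k(1)}$ solutions in any $s$-convex set of $N$ reals. This matches the number of diagonal solutions up to logarithms, which cannot be removed. In particular, Erd\H os's conjecture on sumsets of convex sets holds once the order of convexity exceeds an absolute constant.

In the opposite range $k\geq 2^{s+1}$, we prove the optimal bound $O(N^{2k-s-1})$ for the image of a set of small doubling under an $s$-convex function, with polynomial dependence on the doubling constant. At $k=2^s$ we improve the estimate of Bradshaw, Hanson and Rudnev in both parameters.
\end{abstract}

\maketitle

\section{Introduction}

For finite sets $A_1,\dots,A_k\subset\R$, let $T(A_1,\dots,A_k)$ be the number of solutions to
\[ a_1+\dots+a_k=a_1'+\dots+a_k',\qquad a_i,a_i'\in A_i. \]
When every $A_i$ equals $A$ we write $T_k(A)$, and $E(A):=T_2(A)$ is the additive energy. If $|A|=N$, the diagonal solutions give $T_k(A)\geq N^k$. This paper concerns how close to that value convexity forces $T_k(A)$ to be.

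\begin{define}
Put $\Delta a(x):=a(x+1)-a(x)$. A sequence $a$ on $[N]=\{1,\dots,N\}$ is \emph{$s$-convex} if $a,\Delta a,\dots,\Delta^sa$ are strictly monotone, and its set of values is then an \emph{$s$-convex set}. A $C^s$ function $f$ on an interval is \emph{$s$-convex} if $f,f',\dots,f^{(s)}$ are strictly monotone.
\end{define}

\begin{notation}
We write $X\ll Y$ or $X=O(Y)$ if $|X|\leq CY$, and $X\asymp Y$ if $X\ll Y\ll X$. We write $X\lesssim Y$ if $X\ll Y(\log N)^C$, where always $N\geq2$. The constants may depend on $k$, $s$ and other fixed parameters, but never on the sets or functions.
\end{notation}

Our starting point is the main theorem of \cite{BHR}, which deals with \emph{near-convex} sets, the images of sets of small doubling under convex functions.

\begin{thm}[Bradshaw--Hanson--Rudnev]\label{th:BHR}
Let $A_i=f_i(B_i)$ for $1\leq i\leq k$, where $f_i$ is $s$-convex, $|B_i|=N$ and $|B_i+B_i-B_i|=K_iN$. Put $K=(K_1\cdots K_k)^{1/k}$. If $k=2^s$, then
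\[ T(A_1,\dots,A_k)\ll K^{2(k-1-s+\alpha_s)}N^{2k-1-s+\alpha_s},\qquad \alpha_s=2-(s+2)2^{-s}. \]
The same bound without the factor involving $K$ holds for $s$-convex sets of size $N$.
\end{thm}

Mudgal \cite{Mudgal} obtained a loss tending to zero in place of $\alpha_s$, using many more summands. For sumsets the optimal exponent is known: Bradshaw \cite{Bradshaw}, refining \cite{HRR}, proved that
\begin{equation}\label{e:Br}
|2^sf(B)-(2^s-1)f(B)|\gg K^{-(2^{s+1}-s-2)}N^{s+1}.
\end{equation}
For $s=1$, a recent theorem of Cushman, Demeter and Wu \cite{CDW} implies the nearly optimal bound $T_3(f(B))\ll_\epsilon KN^{4+\epsilon}$.

The set of the first $N$ perfect $(s+1)$-th powers is $s$-convex and has $T_k\gg N^{2k-s-1}$. The most one can hope for is therefore that $s$-convex sets satisfy
\begin{equation}\label{e:conj}
T_k(A)\ll_\epsilon N^\epsilon\big(N^k+N^{2k-s-1}\big).
\end{equation}
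In \cite{BHR} the hope is expressed that enough convexity should bring $T_k(A)$ close to $N^k$. Theorem \ref{th:BHR}, however, saves only about $\log_2k$ in the trivial exponent $2k-1$, however large $s$ is. Our main result achieves the full saving of $k-1$.

\begin{thm}\label{th:main}
For every $k\geq2$ there is an integer $s=s(k)$ such that any $s$-convex sets $A_1,\dots,A_k$ of size at most $N$ satisfy
\[ T(A_1,\dots,A_k)\lesssim N^k. \]
\end{thm}

Thus \eqref{e:conj} holds whenever $s\geq s(k)$. Some logarithmic factor is needed, since $\{\log 1,\dots,\log N\}$ is $s$-convex for every $s$ and has $T_k\gg N^k\log N$. For $k=2$ we get $E(A)\lesssim N^2$. This may be compared with the exponent $2.4554$ for $2$-convex sets in \cite{BHR}, and with Ikeda's $328/137$ for convex sets with negative third differences \cite{Ikeda}. The closest results for general $k$ that we know of concern special sequences. Notably, Salberger and Wooley \cite{SW} proved diagonal behaviour for $d$-th powers with $d$ large in terms of $k$.

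Our second theorem treats the other term of \eqref{e:conj}, in the full generality of Theorem \ref{th:BHR}.

\begin{thm}\label{th:near}
Let $s\geq1$, and let $A_i$ and $K$ be as in Theorem \ref{th:BHR}. If $k\geq2^{s+1}$, then
\begin{equation}\label{e:near}
T(A_1,\dots,A_k)\ll K^{2^{s+1}-s-2}N^{2k-s-1}.
\end{equation}
For $k=2^{s+1}-1$ this holds with an extra factor $\log N$. For $2^s\leq k\leq 2^{s+1}-2$,
\begin{equation}\label{e:mid}
T(A_1,\dots,A_k)\ll K^{k-\sigma}N^{2k-\sigma},\qquad \sigma=s-1+(k+1)2^{-s}.
\end{equation}
The same bounds without the factors involving $K$ hold for $s$-convex sets of size $N$.
\end{thm}

For bounded $K$, estimate \eqref{e:near} is sharp up to a constant, and it is the energy version of \eqref{e:Br} with the same power of $K$. At $k=2^s$, estimate \eqref{e:mid} replaces $\alpha_s$ by $1-2^{-s}$, which is smaller for $s\geq2$. It also at least halves the exponent of $K$.

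We do not prove \eqref{e:conj} in the whole range. That would mean $s(k)=k-1$, and would include Hypothesis K$^*$ for $k$-th powers. Our proof of Theorem \ref{th:main} uses compactness and gives no explicit value of $s(k)$. We also do not know whether that theorem extends to general near-convex sets.

\subsection{Organisation of this paper}
Section \ref{s:prelim} relates convex sequences to smooth functions whose derivatives have constant order of magnitude. Section \ref{s:methods} proves the key result, Proposition \ref{p:key}, which says that a set of solutions of nearly square-root size must contain many collinear points. Sections \ref{s:main} and \ref{s:near} prove Theorems \ref{th:main} and \ref{th:near} respectively, and the latter is independent of Sections \ref{s:methods} and \ref{s:main}. Section \ref{s:app} gives applications.

\section{Preliminaries and Notation}\label{s:prelim}

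Integrals over $\xi$ are taken with respect to Haar probability measure on the Bohr compactification of $\R$, whose characters we denote by $e(a\xi)$, $a\in\R$. With $S_A(\xi):=\sum_{a\in A}e(a\xi)$ we have $T_k(A)=\|S_A\|_{2k}^{2k}$. By H\"older's inequality $T(A_1,\dots,A_k)\leq\prod_iT_k(A_i)^{1/k}$, so it suffices to prove both theorems when the sets coincide.

If $f$ is $s$-convex and $h>0$, then $\Delta_hf(x):=f(x+h)-f(x)$ is $(s-1)$-convex, and likewise for sequences; see \cite{BHR}. The height of a positive fraction $u/v$ in lowest terms is $h(u/v):=\max(u,v)$.

\begin{define}
A smooth function $f$ on a compact interval $I$ is \emph{$t$-regular} if, for $1\leq j\leq t$,
\[ \mu_j(f):=\min_I|f^{(j)}|>0\qquad\text{and}\qquad \max_I|f^{(j)}|\leq4^j\mu_j(f). \]
\end{define}

Regularity is preserved by restriction and by affine changes of either variable. The mean value theorem gives
\begin{equation}\label{e:mu}
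\mu_{j+1}(f)\ll\mu_j(f)/|I|\qquad(1\leq j<t).
\end{equation}

\begin{lem}\label{l:extend}
Let $a$ be a sequence on $[N]$, with $N$ large in terms of $t$. Suppose that for $1\leq j\leq t+1$ the sequence $\Delta^ja$ is nonzero, has constant sign and varies by a factor of at most $2$. Then $a$ extends to a $t$-regular function on $[1,N]$.
\end{lem}

\begin{proof}
As in \eqref{e:mu}, $\max|\Delta^{j+1}a|\ll\min|\Delta^ja|/N$. Let $p_m$ be the polynomial of degree at most $t$ agreeing with $a$ at $m',\dots,m'+t$, where $m'=\min(m,N-t)$. Then $p_{m+1}-p_m$ is either zero or $\Delta^{t+1}a(m)\binom{x-m-1}{t}$. Fix a smooth $\chi$ equal to $0$ near $0$ and to $1$ near $1$, and put $f=p_m+\chi(x-m)(p_{m+1}-p_m)$ on $[m,m+1]$. Newton's formula gives $f^{(j)}=\Delta^ja(m')(1+O(1/N))$ there, for $1\leq j\leq t$.
\end{proof}

The next lemma lets us arrange these hypotheses. Its last step is an argument of Chang \cite{Chang}.

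\begin{lem}\label{l:dec}
Let $a$ be a strictly monotone sequence on an interval $I$ of at most $N$ integers. Suppose that $\Delta^Da$ is monotone, nonzero and of constant sign. Then $I$ can be partitioned into intervals $J$, on each of which $\Delta^Da$ varies by a factor of at most $2$, such that
\[ \|S_{a(I)}\|_{2k}^2\ll\log N\sum_J\|S_{a(J)}\|_{2k}^2. \]
\end{lem}

\begin{proof}
After reflecting and changing sign, we may assume that $I=[N]$ and that $\Delta^Da$ is positive and nondecreasing. Write $a=P+b$, where $P$ has degree less than $D$ and agrees with $a$ on $[D]$. For $x>D$ we have $b(x)=\sum_{y\leq x-D}\binom{x-y-1}{D-1}\Delta^Da(y)$. Hence $2^\nu\leq b(x)\leq N^D2^{\nu+1}$ on the interval
\[ J_\nu:=\{x>D:\ 2^\nu\leq\Delta^Da(x-D)<2^{\nu+1}\}. \]
Our partition consists of $[D]$ and the $J_\nu$.

Any sum $\sum_{i\leq2k}\pm P(x_i)$ is the value of a fixed real linear form $\ell$ at an integer point of the box $[-2kN^D,2kN^D]^D$. Choose integer points $v_1,\dots,v_D$ of the box in turn, each minimising $|\ell|$ outside the span of its predecessors. If $j$ is least such that a nonzero integer point $v$ of the box lies in the span of $v_1,\dots,v_j$, then Cramer's rule gives $|\ell(v_j)|\leq|\ell(v)|\leq N^{O(1)}|\ell(v_j)|$. Consequently only $O(\log N)$ of the intervals $[2^{\nu-1},N^D2^{\nu+2}]$ contain a value of $|\sum\pm P(x_i)|$. Call these $\nu$ exceptional.

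Split the other $\nu$ into $O(\log N)$ classes, within each of which distinct members differ by at least $\log_2(8kN^D)$. Consider a solution of $\sum\pm a(x_i)=0$ with all variables from one class. If the largest $\nu$ involved occurred only once, then $|\sum\pm P(x_i)|=|\sum\pm b(x_i)|$ would make it exceptional. So two variables lie in the same $J_\nu$. If $S=\sum_\nu S_{a(J_\nu)}$ is the sum over the class, it follows that
\[ \|S\|_{2k}^{2k}\ll\sum_\nu\int|S_{a(J_\nu)}|^2|S|^{2k-2}\leq\|S\|_{2k}^{2k-2}\sum_\nu\|S_{a(J_\nu)}\|_{2k}^2. \]
The triangle and Cauchy--Schwarz inequalities, applied to the classes, the exceptional intervals and $[D]$, finish the proof.
\end{proof}

\section{Methods}\label{s:methods}

Call a line in $\R^n$ \emph{basic} if at most two coordinates vary along it. The diagonal solutions of the energy equation lie on such lines. The following proposition gives a power saving over square-root size when rich basic lines are absent.

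\begin{prop}\label{p:key}
For every $n\geq1$ there are $c_n\in(0,1/4]$ and an integer $t_n$ with the following property. For $1\leq i\leq n$ let $f_i$ be $t_n$-regular on an interval $I_i$ of length $N_i\geq1$, and suppose that $N:=\max_iN_i\geq t_n$. Let $X$ be a set of integer points of $\prod_iI_i$ satisfying
\begin{equation}\label{e:ineq}
|f_1(x_1)+\dots+f_n(x_n)|\leq\tfrac13\min_{i\leq n,\ j\leq t_n}\mu_j(f_i).
\end{equation}
If no basic line contains $N^{c_n}$ points of $X$, then $|X|\leq N^{-c_n}(N_1\cdots N_n)^{1/2}$.
\end{prop}

The idea is to look at a smallest algebraic variety containing many of the solutions. If all functional equations $\sum g_i(x_i)=0$ on this variety have polynomial $g_i$, the determinant method produces a smaller variety. Otherwise some $g_i$ has a singularity, which forces polynomial values of the variables to share prime factors, and we count using the divisor bound.

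\subsection{The determinant method}
We use two published results. The first is due to Bombieri and Pila \cite{BP}: an absolutely irreducible plane curve of degree $d\geq2$ has $O_{d,\epsilon}(B^{1/d+\epsilon})$ integer points in $[-B,B]^2$. The second is the Yomdin--Gromov lemma \cite{Gromov,PW}: a semialgebraic subset of $[0,1]^m$ of dimension less than $m$ is covered by the images of maps $(0,1)^{m-1}\to\R^m$ whose derivatives of order at most $r$ are bounded by $1$, and the number of maps depends only on $m$, $r$ and the complexity of the set. Here complexity means a bound for the number and degrees of the defining polynomials.

The next lemma is the argument of Pila and Wilkie \cite{PW}, applied to points near a set as in Habegger \cite{Habegger}.

\begin{lem}\label{l:det}
Let $m\geq2$ and $\eta>0$. There are $E$ and $C_1$, depending only on $m$ and $\eta$, with the following property. Let $W\subset[0,N]^m$ be semialgebraic of dimension less than $m$, with $N$ a large integer. Then the integer points of $[0,N]^m$ within $N^{-C_1}$ of $W$ lie in the zero sets of $O(N^\eta)$ nonzero integer polynomials of degree at most $E$, with coefficients at most $N^{C_1}$ in size. The implied constant, and how large $N$ must be, depend only on $m$, $\eta$ and the complexity of $W$.
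\end{lem}

\begin{proof}
Let $M=\binom{E+m}{m}$, and let $r$ be the largest integer with $\binom{r+m-2}{m-1}\leq M/2$. Then $r\gg_mE^{m/(m-1)}$, so we can fix $E$ with $\eta r/(m-1)>2E$. Parametrise $W/N$ by the Yomdin--Gromov lemma, and cut the domains into $O(N^\eta)$ cubes of side at most $\delta=N^{-\eta/(m-1)}$. Take $C_1$ so large that $N^{-C_1}\leq\delta^r$.

Let $z_1,\dots,z_M$ be integer points with every $z_a/N$ within $\delta^r$ of the image of one cube. Form the $M\times M$ matrix of all monomials of degree at most $E$ evaluated at the $z_a/N$. By Taylor's theorem it differs by $O(\delta^r)$ from a matrix of rank at most $M/2$ with bounded entries. Its determinant is therefore $O(\delta^{rM/2})$. It is also an integer multiple of $N^{-EM}$, so it vanishes. Thus all the integer points belonging to one cube satisfy a single polynomial equation of degree at most $E$. By Cramer's rule its coefficients can be taken to be integers of size at most $M!N^{EM}$.
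\end{proof}

\subsection{Functional equations on a variety}
The elimination at the start of the next proof goes back to Abel and is standard in web geometry; see Pirio \cite{Pirio}.

\begin{prop}\label{p:alg}
Let $V\subset\mathbb A^n$, $n\geq2$, be a geometrically irreducible variety over a subfield $\K$ of $\C$, with function field $\F$. Suppose that any two coordinate functions are algebraically independent, and that each $\K(x_i)$ is algebraically closed in $\F$. Then one of the following holds.
\begin{enumerate}
\item[(i)] There are $D\geq1$ and differential operators $\cD_1,\dots,\cD_n$ on $V$, with coefficients in $\F$, such that
\[ \cD_i\big(g_1(x_1)+\dots+g_n(x_n)\big)=g_i^{(D)}(x_i) \]
as a formal identity in the functions $g_j$.
\item[(ii)] There is a nonempty $J\subset[n]$, and for each $i\in J$ there are a nonzero polynomial $R_i$ over $\K$, a nonconstant irreducible factor $r_i$ of $R_i$ and an integer $e_i\geq2$, with the following property. The variety
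\[ V_i:=\{x\in V:\ R_j(x_j)\neq0\text{ for all }j\in J\setminus\{i\}\} \]
has a projective resolution of singularities $\widetilde V_i\to V_i$ on which the divisor of $r_i(x_i)$ is divisible by $e_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the $\F$-vector space with basis the symbols $u_i^{(l)}$, for $i\in[n]$ and $l\geq0$, and write $u_i=u_i^{(0)}$. A derivation $\partial$ of $\F/\K$ acts on it by
\[ \partial(cu_i^{(l)})=(\partial c)u_i^{(l)}+c(\partial x_i)u_i^{(l+1)}. \]
This makes it a module over the differential operators on $V$. Let $\cM$ be its quotient by the submodule generated by $u_1+\dots+u_n$, and let $\cM_i\subset\cM$ be the span of the $u_i^{(l)}$, $l\geq0$. Statement (i) says that $u_i^{(D)}=0$ in $\cM$ for all $i$.

\emph{The equations $\cL_i$.} For $j\neq i$ choose a derivation $\partial_{ij}$ with $\partial_{ij}x_i=1$ and $\partial_{ij}x_j=0$. Applying $\prod_{j\neq i}\partial_{ij}$ to $\sum u_j$ expresses $u_i^{(n-1)}$ in terms of the $u_j^{(l)}$ with $l\leq n-2$. These elements therefore span $\cM$, which is finite-dimensional.

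Let $\rho_i=\dim\cM_i$, so that there is a unique relation $u_i^{(\rho_i)}+\sum_{l<\rho_i}c_lu_i^{(l)}=0$. A derivation killing $x_i$ turns this into a relation of lower order, and hence kills every $c_l$. So the $c_l$ are algebraic over $\K(x_i)$ and lie in $\K(x_i)$. They define a monic ordinary differential operator $\cL_i$ of order $\rho_i$ with rational coefficients.

Let $z\in V(\C)$ lie outside a suitable proper subvariety. We claim that
\begin{equation}\label{e:rel}
\parbox{0.82\textwidth}{every solution $g_i$ of $\cL_i$ near $x_i(z)$ is part of an identity $\sum_jg_j(x_j)=0$ near $z$, in which each $g_j$ is a solution of $\cL_j$.}
\end{equation}
Indeed, extend the basis $u_i^{(l)}$, $l<\rho_i$, to a basis of $\cM$. By the Frobenius theorem there is an $\F$-linear map $\varphi$ from $\cM$ to meromorphic germs at $z$ which commutes with derivations, and sends this basis to holomorphic germs with any prescribed values at $z$. Since $d\varphi(u_j)=\varphi(u_j^{(1)})\,dx_j$, we have $\varphi(u_j)=g_j(x_j)$ for a solution $g_j$ of $\cL_j$. The initial data of $g_i$ are at our disposal, and \eqref{e:rel} follows.

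Let $\Sigma_i$ be the set of $\theta\in\C$ near which $\cL_i$ does not have $\rho_i$ independent holomorphic solutions. It is finite and consists of numbers algebraic over $\K$. Put $J=\{i:\Sigma_i\neq\emptyset\}$.

\emph{The case $J\neq\emptyset$.} For $i\in J$ choose $R_i\neq0$ over $\K$ vanishing on $\Sigma_i$, and let $r_i$ be the minimal polynomial of some $\theta\in\Sigma_i$. Take any projective resolution $\widetilde V_i\to V_i$. Every prime divisor over $\K$ on which $r_i(x_i)$ vanishes, say to order $\nu$, has a complex component on which $x_i-\theta$ vanishes to order $\nu$. Near a general point of this component take a small coordinate polydisc $\Omega$ on which $x_i=\theta+\tau^\nu$, with $\tau$ one of the coordinates.

For $j\neq i$ the function $x_j$ avoids $\Sigma_j$ on $\widetilde V_i$. So for every local solution $g_j$ of $\cL_j$, the function $g_j(x_j)$ extends holomorphically to $\Omega$. By \eqref{e:rel}, applied at a general point of $\Omega$, the same is true of $g_i(\theta+\tau^\nu)$ for every solution $g_i$ of $\cL_i$. All solutions of $\cL_i$ near $\theta$ are thus convergent power series in $(x-\theta)^{1/\nu}$. Hence the local monodromy at $\theta$ has finite order $e_i$ dividing $\nu$, and $e_i\neq1$ because $\theta\in\Sigma_i$. As $e_i$ does not depend on the prime divisor, (ii) holds. If there is no such divisor, take $e_i=2$.

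\emph{The case $J=\emptyset$.} Now all solutions of each $\cL_i$ are entire. We will show that they are polynomials. It then follows that $\cL_i$ is a right factor of $(d/dx)^D$ for large $D$, since the remainder has order less than $\rho_i$ and kills $\rho_i$ independent functions. This gives (i).

Extend scalars to $\C$. The field $\C(x_i)$ remains algebraically closed in $\C(V)$, because $\F/\K(x_i)$ is a regular extension. Write a submodule of $\cM_i$ in reduced echelon form with respect to the basis $u_i^{(l)}$. The entries are killed by every derivation killing $x_i$, so they lie in $\C(x_i)$. A composition series of $\cM_i$ therefore puts the first-order system equivalent to $\cL_i$ into block triangular form over $\C(x_i)$. Each diagonal block $A(x_i)$ comes from a composition factor with a basis $\mathbf v$ satisfying $d\mathbf v=A(x_i)\mathbf v\,dx_i$.

Since $\cM_i\subset\sum_{j\neq i}\cM_j$, the Jordan--H\"older theorem shows that this is also a composition factor of some $\cM_j$ with $j\neq i$. So it has a second basis $\mathbf w$ with $d\mathbf w=A^*(x_j)\mathbf w\,dx_j$. Writing $\mathbf v=\Phi\mathbf w$, with $\Phi$ invertible over $\C(V)$, we get
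\[ d\Phi=A(x_i)\Phi\,dx_i-\Phi A^*(x_j)\,dx_j. \]
Restrict this to an algebraic curve through a general point of $V$ on which $x_j$ is constant and $x_i$ is not. We find that $Y'=AY$ has a fundamental matrix of algebraic functions. By variation of constants, every solution of $\cL_i$ is built from algebraic functions by finitely many sums, products and integrations. It therefore has polynomial growth on the slit exterior of a large disc. Being entire, it is a polynomial.
\end{proof}

\subsection{Proof of Proposition \ref{p:key}}
By \eqref{e:ineq}, any $n-1$ coordinates of a point of $X$ determine the remaining one. This settles $n=1$, with $c_1=1/4$. Let $n\geq2$ and assume the result for fewer variables. Put
\[ \kappa=\min(c_1,\dots,c_{n-1}),\qquad c=\kappa^2/(100n),\qquad \Pi=(N_1\cdots N_n)^{1/2}. \]
We claim that $c_n=c/2$ works for some $t_n$.

If not, take a counterexample for each value of $t_n$ and pass to an ultraproduct. Then $N$ is an infinite hyperreal, the $f_i$ are $t$-regular for every standard $t$, and the left side of \eqref{e:ineq} is at most $\mu_j(f_i)/3$ for all $i$ and all standard $j\geq1$. The internal set $X$ has more than $N^{-c/2}\Pi$ points, and no basic line contains $N^{c/2}$ of them. After integer translations, $I_i\subset[0,2N_i]$.

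In this proof all implied constants are standard, and $U\preceq U'$ means that $U\leq N^\eta U'$ for every standard $\eta>0$. Let $\cO$ be the ring of hyperintegers of size $N^{O(1)}$, and let $\K$ be its field of fractions. This field has characteristic zero and cardinality at most that of the continuum, so it embeds in $\C$. By the divisor bound, a nonzero element of $\cO$ has $\preceq1$ divisors. We also need the following fact.
\begin{equation}\label{e:thin}
\parbox{0.82\textwidth}{Let $G\in\cO[x,y]$ be absolutely irreducible, with leading term $uy^e$ in $y$, where $u\in\cO$ and $e\geq2$. If $1\leq B\leq N^{O(1)}$, then $G(x,\cdot)$ has a hyperinteger root for $\preceq B^{1/2}$ hyperintegers $|x|\leq B$.}
\end{equation}
This is trivial if $B\preceq1$. Otherwise all the roots are at most $B^E$ in size for some standard $E>\deg G$. We then apply the Bombieri--Pila theorem to $G(x,y+x^E)$, which has degree $eE$, in the box $[-2B^E,2B^E]^2$.

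\medskip\noindent\emph{Step 1: a minimal variety.}
Every $N_i$ is at least $N^\kappa$. Otherwise, fixing $x_i$ and using the induction hypothesis would give $|X|\leq2N^{-\kappa/2}\Pi$.

Call an internal set $Y\subset X$ \emph{large} if $|Y|\geq N^{\eta-c}\Pi$ for some standard $\eta>0$. Let $J$ be a nonempty proper subset of $[n]$, and let $\pi_J$ be the corresponding projection. By induction, each fibre of $\pi_J$ on $X$ has at most $N^{-\kappa^2}\prod_{i\notin J}N_i^{1/2}$ points. Hence
\begin{equation}\label{e:proj}
|\pi_J(Y)|\geq N^{\kappa^2/2}\prod_{i\in J}N_i^{1/2}\qquad\text{for every large }Y.
\end{equation}

By noetherianity there is a minimal Zariski closed $V\subset\mathbb A^n_\K$ containing a large set. Replace $X$ by $X\cap V$. Then $V$ is irreducible and $X$ is dense in it, so $V$ is geometrically irreducible. Removing the points of a proper subvariety leaves at least half of $X$, and we do this freely.

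We check the hypotheses of Proposition \ref{p:alg}. By \eqref{e:proj}, no coordinate is constant on $V$. If $x_i$ and $x_j$ were algebraically dependent, then $|\pi_{\{i,j\}}(X)|\ll\min(N_i,N_j)$, which contradicts \eqref{e:proj} when $n\geq3$. When $n=2$, dependence means that $V$ is a curve with at least $N^{(1+\kappa)/2-c}$ points of $X$. By Bombieri--Pila it is a line, contrary to hypothesis. So for $n=2$ we have $V=\mathbb A^2$, and alternative (i) holds with $D=1$.

Suppose that some $w\in\K(V)$ is algebraic of degree at least $2$ over $\K(x_i)$. After multiplying $w$ by a polynomial in $x_i$, its minimal polynomial $G(x_i,y)$ is monic in $y$ with coefficients in $\cO[x_i]$. It is absolutely irreducible, since $V$ is geometrically irreducible. Wherever $w$ is defined on $X$, its value is a hyperrational root of $G(x_i,\cdot)$, and hence a hyperinteger. By \eqref{e:thin}, $x_i$ takes $\preceq N_i^{1/2}$ values on these points, again contradicting \eqref{e:proj}.

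Thus Proposition \ref{p:alg} applies, and we rule out its two alternatives.

\medskip\noindent\emph{Step 2: alternative \textup{(i)}.}
Number the coordinates so that $x_1,\dots,x_m$ is a transcendence basis, where $m\geq2$, and let $\pi$ be the projection to these coordinates. Choose $h\in\cO[x_1,\dots,x_n]$, nonzero on $V$, such that on $V^\circ=V\cap\{h\neq0\}$ the map $\pi$ is \'etale and the coefficients of the $\cD_i$ are regular. We express the $\cD_i$ in terms of the partial derivatives with respect to $x_1,\dots,x_m$, and let $l$ bound their orders. We may assume $X\subset V^\circ$. Since $|h|\geq1$ on $X$, the coefficients are at most $N^{C_0}$ in size there, for some standard $C_0$.

Fix a standard $\eta\in(0,1)$ so small that $N^{-(n+2)\eta}|X|$ points still form a large set. Take $C_1$ from Lemma \ref{l:det}, put $C=l(C_1+1)+C_0+1$, and choose a standard $t>(C+D)/\eta$.

Some box in $\prod_iI_i$ with sides at most $N_iN^{-\eta}$ contains a set $Y$ of $\gg N^{-n\eta}|X|$ points of $X$. Let $p_i$ be the Taylor polynomial of $f_i$ of degree $t-1$ at a corner of this box. By \eqref{e:mu}, on the box,
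\[ f_i-p_i\ll\mu_D(f_i)N^{D-\eta t},\qquad p_i^{(D)}=f_i^{(D)}\big(1+O(N^{-\eta})\big). \]
Choose $i_0$ maximising $\mu_D(f_i)$, and put $P=\mu_D(f_{i_0})^{-1}\sum_ip_i(x_i)$. The right side of \eqref{e:ineq} is $\ll\mu_D(f_{i_0})N^{D-t}$, by \eqref{e:mu} for the longest interval. Consequently
\[ |P|\leq N^{-C}\quad\text{and}\quad|\cD_{i_0}P|\geq1/2\qquad\text{on }Y. \]
So at each point of $Y$, some partial derivative of $P|_V$ of order between $1$ and $l$ is $\gg N^{-C_0}$ in size. Partial derivatives of order $j$ are combinations of the $j$-th derivatives in finitely many fixed directions. Hence, for some unit vector $v\in\R^m$ and some $1\leq j\leq l$, a positive proportion of $Y$ lies in
\[ Z:=\{x\in V^\circ\cap[0,2N]^n:\ |P(x)|\leq N^{-C},\ |\partial_v^jP(x)|\geq N^{-C_0-1}\}. \]
This is an ultraproduct of real semialgebraic sets of bounded complexity.

The part of $Z$ above a line in direction $v$ consists of $O(1)$ points and $O(1)$ graphs over intervals. The graphs are smooth because $\pi$ is \'etale. Taking a $j$-th finite difference of $P$ along such a graph shows that its interval has length $\ll N^{-(C-C_0-1)/j}\leq N^{-C_1-1}$. Every point of $\pi(Z)$ is therefore within $N^{-C_1-1/2}$ of the boundary of $\pi(Z)$. This boundary is semialgebraic, of bounded complexity and of dimension less than $m$.

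By Lemma \ref{l:det}, some nonzero polynomial in $\cO[x_1,\dots,x_m]$ vanishes at $\gg N^{-(n+1)\eta}|X|$ points of $X$. These points form a large set in a proper subvariety of $V$, contradicting minimality.

\medskip\noindent\emph{Step 3: alternative \textup{(ii)} and shared primes.}
Here we may assume $n\geq3$. Scale $R_i$ and $r_i$ so that $r_i$ divides $R_i$ over $\cO$. Remove the points of $X$ at which some $R_i(x_i)$ vanishes, or above which some $\widetilde V_i\to V_i$ is not an isomorphism.

Since $\widetilde V_i$ is smooth, it is covered by finitely many affine charts on which $r_i(x_i)$ is a unit times an $e_i$-th power. These data spread out over $\cO[1/b]$ for some nonzero $b\in\cO$. That is, $\widetilde V_i$ is the generic fibre of a scheme $\mathcal V_i$ which is projective over the open set $\prod_{j\in J\setminus\{i\}}R_j(x_j)\neq0$ of $\mathbb A^n_{\cO[1/b]}$, and which has a cover with the same property. We take one $b$ for all $i$, divisible by the leading coefficients of the $R_i$.

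Let $x\in X$, and let $p$ be a hyperinteger prime. If $p\nmid b\prod_{j\in J\setminus\{i\}}R_j(x_j)$, the valuative criterion of properness lifts $x$ to a point of $\mathcal V_i$ over the valuation ring $\{z\in\K:v_p(z)\geq0\}$. This point lies in one of the charts. Therefore
\begin{equation}\label{e:power}
e_i\mid v_p(r_i(x_i))\qquad\text{whenever }p\nmid b\prod_{j\in J\setminus\{i\}}R_j(x_j).
\end{equation}

We now count, in the spirit of Karatsuba's bound for sums of reciprocals (see \cite{BGaraev}). For $i\in J$ and $A\subset J\setminus\{i\}$, let $q_i(A)$ be the product of the primes $p\nmid b$ that divide both $R_i(x_i)$ and $\prod_{j\in A}R_j(x_j)$. Pass to a large $Y\subset X$ on which each $q_i(A)$ lies in a fixed interval $[Q_i(A),2Q_i(A))$, with $Q_i(A)$ a power of $2$. We omit the argument when $A=J\setminus\{i\}$.

Let $Z_i(A)$ be the greatest number of values that $x_i$ takes on $Y$ when the $x_j$ with $j\in A$ are prescribed. These $x_j$ leave $\preceq1$ possibilities for $q_i(A)$. Each leaves $\preceq1$ residue classes for $x_i$, namely the roots of $R_i$ modulo $q_i(A)$. So
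\begin{equation}\label{e:Z1}
Z_i(A)\preceq\max\big(1,N_i/Q_i(A)\big).
\end{equation}
If $Q_i\leq N_i$, we also have
\begin{equation}\label{e:Z2}
Z_i(A)\preceq(N_iQ_i)^{1/2}/Q_i(A).
\end{equation}
To see this, choose $q_i(A)$, and then its multiple $q_i$ in $O(Q_i/Q_i(A))$ ways. Write $x_i=x'+q_iz$, with $\preceq1$ choices of the residue $x'$ and with $|z|\ll N_i/Q_i$. By \eqref{e:power}, $r_i(x_i)=uy^{e_i}$ for one of the $\preceq1$ divisors $u$ of $(bq_i)^{e_i}$. The polynomial $uy^{e_i}-r_i(x'+q_iz)$ is absolutely irreducible by Eisenstein's criterion. So \eqref{e:thin} leaves $\preceq(N_i/Q_i)^{1/2}$ values of $z$, which proves \eqref{e:Z2}.

Whenever $J\setminus\{i\}=A\sqcup B$ we have $Q_i\ll Q_i(A)Q_i(B)$. Using \eqref{e:Z2} if $Q_i\leq N_i$, and \eqref{e:Z1} otherwise, we obtain
\begin{equation}\label{e:ZZ}
Z_i(A)Z_i(B)\preceq N_i.
\end{equation}
Order $J$ in any way, and count $\pi_J(Y)$ once by choosing the coordinates forwards and once backwards. This gives
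\begin{equation}\label{e:fb}
|\pi_J(Y)|^2\leq\prod_{i\in J}Z_i(\{j\text{ before }i\})\,Z_i(\{j\text{ after }i\})\preceq\prod_{i\in J}N_i.
\end{equation}
By \eqref{e:proj}, it follows that $J=[n]$.

\medskip\noindent\emph{Step 4: near equality.}
Now $|Y|^2\geq N^{-2c}\prod_iN_i$. As the order in \eqref{e:fb} is arbitrary, \eqref{e:ZZ} shows that
\begin{equation}\label{e:eq}
Z_i(A)Z_i(B)\succeq N^{-2c}N_i\qquad\text{whenever }[n]\setminus\{i\}=A\sqcup B.
\end{equation}
For $A=\emptyset$ we have $Z_i(B)=1$, and comparison with \eqref{e:Z2} gives $Q_i\succeq N^{-4c}N_i$ for every $i$.

Renumber so that $N_1=N$. Since $Q_1\ll\prod_{j>1}Q_1(\{j\})$, we may further arrange that
\[ G:=\min\big(N,Q_1(\{2\})\big)\geq N^{1/n}. \]
Put $A=\{3,\dots,n\}$. By \eqref{e:Z1} we have $Z_1(\{2\})\preceq N/G$, and so $Z_1(A)\succeq N^{-2c}G$ by \eqref{e:eq}. Moreover $Q_2(\{1\})=Q_1(\{2\})$, whence
\[ N_i/Q_i(A)\ll\min\big(N,\,N_iQ_1(\{2\})/Q_i\big)\preceq N^{4c}G\qquad(i=1,2). \]

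Fix $x_3,\dots,x_n$ attaining $Z_1(A)$. For $i=1,2$, fix also $q_i(A)$ and the class of $x_i$ modulo $q_i(A)$, which costs a factor $\preceq1$. Parametrise the two resulting progressions. This can only increase the quantities $\mu_j(f_i)$. We are left with $\succeq N^{-2c}G$ solutions of a two-variable inequality \eqref{e:ineq}, on intervals whose greater length $N'$ satisfies $N^{1/2n}\leq N'\preceq N^{4c}G$. No line contains $N'^\kappa\geq N^{c/2}$ of these solutions. By the case of two variables, their number is at most $N'^{1-\kappa}\preceq N^{4c-\kappa/2n}G$. This is a contradiction, because $6c<\kappa/2n$. Proposition \ref{p:key} is proved. \qed

\section{Proof of Theorem \ref{th:main}}\label{s:main}

Proposition \ref{p:key} leaves us with the solutions that lie on rich basic lines. We will show that a function producing many such lines behaves like a logarithm. For logarithms we use the proposition a second time.

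\begin{lem}\label{l:log}
Let $j,C\geq1$, and put $C'(j,C)=t_{2j}+C+4$. Let $H$ be a power of $2$, let $\beta\in\R$, and let $\lambda_1,\dots,\lambda_j\in[1/C,C]$ differ pairwise by at least $H^{-C}$. Then
\[ \sum\frac1{h(\gamma_1)\cdots h(\gamma_j)}\ll H^{-c_{2j}/2}, \]
where the sum is over positive rationals with $H\leq\max_ih(\gamma_i)<2H$ and
\[ \Big|\sum_i\lambda_i\log\gamma_i+\beta\Big|\leq H^{-C'(j,C)}. \]
\end{lem}

\begin{proof}
Write $C'=C'(j,C)$ and assume that $H$ is large. Put $\gamma_i=z_i/z_{i+j}$ in lowest terms, and restrict each $z_l$ to a dyadic interval $[N_l,2N_l)$, so that $\max N_l=H$. The functions $\pm\lambda_i\log z$ are regular to every order on these intervals, and our inequality implies \eqref{e:ineq}.

We claim that no basic line contains four of the solutions. Otherwise some function
\[ w(\tau)=\lambda\log(z+b\tau)+\lambda'\log(z'+b'\tau) \]
varies by at most $2H^{-C'}$ over four integers $\tau\in[0,H]$. Here $z,z'$ are two of the variables, $\lambda,\lambda'$ are their signed coefficients, and $b,b'$ are integers, both necessarily nonzero. By the mean value theorem, the linear function
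\[ (z+b\tau)(z'+b'\tau)w'(\tau)=(\lambda+\lambda')bb'\tau+\lambda bz'+\lambda'b'z \]
is $O(H^{2-C'})$ at two points of $[0,H]$ at least $1$ apart. Both its coefficients are thus $O(H^{3-C'})$. The first coefficient shows that $z$ and $z'$ are the numerator and denominator of the same $\gamma_i$. The second then gives $bz'=b'z$. So the four points represent one fraction, contrary to coprimality.

By Proposition \ref{p:key} there are at most $H^{-c_{2j}}\prod_lN_l^{1/2}$ solutions, and each has $\prod_ih(\gamma_i)\geq\prod_lN_l^{1/2}$. It remains to sum over the $O(\log^{2j}H)$ dyadic boxes.
\end{proof}

\begin{prop}\label{p:reg}
For every even $k$ there is a $t$ with the following property. If $F$ is $t$-regular on $[-1,2]$ and $\mathcal G=\{0,1/N,\dots,1\}$, then $T_k(F(\mathcal G))\lesssim N^k$.
\end{prop}

\begin{proof}
We first fix parameters, all depending only on $k$. Put
\[ \rho=c_{2k}/2,\qquad\theta=\min_{j\leq k}c_{2j}/2,\qquad C_1=256,\qquad C_{j+1}=k\big(C'(j,C_j)+1\big), \]
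and let $C=C_{k+1}$. Choose integers $r_0$, $r$ and $t$ in turn with
\[ \rho(r_0-1)\geq C,\quad 2C/r_0\leq\theta/4,\quad\rho(r-2)\geq2r_0+C,\quad t\geq\max(r,r_0+3,t_{2k}). \]
Assume that $N$ is large, and write $\omega=N^{-2r_0-C}$.

Scale $F$ so that $1\leq F'\leq4$, and put $\Lambda=F''(0)$. Then $|F''|\asymp|\Lambda|\ll1$, and $F^{(j)}\ll|\Lambda|$ for $2\leq j\leq t$. Define
\[ \phi=\Lambda(F')^2/F'',\qquad\psi=\Lambda F-\phi\log F'. \]
Then $1/C_1\leq\phi\leq C_1$, the first $t-2$ derivatives of $\phi$ are $O(1)$, and $\psi'=-\phi'\log F'$. Note that $\phi$ is constant when $F$ is a logarithm.

\medskip\noindent\emph{Step 1: special triples.}
Call $(x,y,\alpha)$ \emph{special} if $(x,y)$ is one of $r$ points of $\mathcal G^2$ which lie on a line of slope $\alpha$, are within $N^{-\rho}$ of each other, and give the same value of $F(x)-F(y)$. Then $\alpha\in[1/4,4]$ is rational, $h(\alpha)\leq N^{1-\rho}$, and $(y,x,1/\alpha)$ is special as well. Put
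\[ S=S_{F(\mathcal G)},\qquad G(\xi)=\sum_{(x,y,\alpha)\text{ special}}e\big((F(x)-F(y))\xi\big). \]

Consider the solutions of $\sum_{i\leq k}F(x_i)=\sum_{i\leq k}F(y_i)$ in which no pair $(x_i,y_j)$ belongs to a special triple. Suppose that a basic line contains $N^{2\rho}$ of them. Exactly two variables vary along it. They are on opposite sides of the equation, since $F$ is strictly convex or concave. Some $r$ consecutive points are within $N^{-\rho}$ of each other, and this produces a special triple, a contradiction. By Proposition \ref{p:key} there are at most $N^k$ such solutions. Hence $\|S\|_{2k}^{2k}\leq N^k+k^2\int|G||S|^{2k-2}$, and H\"older's inequality gives
\begin{equation}\label{e:SG}
\|S\|_{2k}^{2k}\ll N^k+\|G\|_k^k.
\end{equation}

Let $(x,y,\alpha)$ be special. The function $F(x+\tau)-F(y+\alpha\tau)$ takes one value at $r$ points with $|\tau|\leq N^{-\rho}$, and its $r$-th derivative is $O(|\Lambda|)$. By Rolle's theorem its first two derivatives are $O(|\Lambda|\omega)$ on this range. Therefore, for $|\tau|\leq N^{-\rho}$,
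\begin{equation}\label{e:inv}
F'(x+\tau)=\alpha F'(y+\alpha\tau)+O(|\Lambda|\omega),\qquad\phi(x+\tau)=\phi(y+\alpha\tau)+O(\omega).
\end{equation}
In particular,
\begin{equation}\label{e:logform}
\Lambda\big(F(x)-F(y)\big)=\phi(x)\log\alpha+\psi(x)-\psi(y)+O(\omega).
\end{equation}

Suppose that $(x',y',\alpha)$ is also special and $|x'-x|\leq N^{-\rho}$. Then \eqref{e:inv} gives $y'-y-\alpha(x'-x)\ll\omega$. The left side has denominator at most $N^2$, so it vanishes. Thus
\begin{equation}\label{e:space}
\text{distinct special triples of slope $\alpha$ have }|x'-x|\gg h(\alpha)/N.
\end{equation}

\medskip\noindent\emph{Step 2: most special triples are nearly critical for $\phi$.}
Fix a power of two $q\leq N^{1-\rho}$, and consider the triples with $q\leq h(\alpha)<2q$. Cover $[0,1]$ by $O(q^\rho)$ intervals $J$ of length at most $q^{-\rho}$. For $x_0\in(q/N)\Z\cap[0,1]$, group together the triples with $x_0\leq x<x_0+q/N$ and $y\in J$. By \eqref{e:space}, a group contains $O(1)$ triples of each slope. So the groups with fewer than $r_0$ slopes contain $\ll(N/q)q^\rho\leq N$ triples in all.

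Suppose that a group has $r_0$ different slopes. Choose a triple for each, and put $y_\alpha=y+\alpha(x_0-x)$. These points are within $O(q^{-\rho})$ of $J$, and by \eqref{e:inv},
\[ \alpha F'(y_\alpha)=F'(x_0)+O(\omega),\qquad\phi(y_\alpha)=\phi(x_0)+O(\omega). \]
The slopes are $\gg q^{-2}$ apart, so the first relation shows that the $y_\alpha$ are too. By the second relation, Lagrange interpolation and Rolle's theorem,
\[ \phi'\ll q^{-\rho(r_0-1)}+q^{2r_0}\omega\ll q^{-C}\qquad\text{on }J. \]

Let $\mathcal P_q$ be the set of triples with $q\leq h(\alpha)<2q$ and $|\phi'(x)|,|\phi'(y)|\leq C_0q^{-C}$, where $C_0$ is the implied constant just obtained. Let $G_q$ be the corresponding part of $G$. By the symmetry between $x$ and $y$, we have $G=\sum_qG_q+O(N\log N)$, and each $G_q$ is real. As $k$ is even, $\|G_q\|_k^k$ is the number of $k$-tuples of triples $(x_i,y_i,\alpha_i)\in\mathcal P_q$ with
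\begin{equation}\label{e:tuple}
\sum_{i\leq k}\big(F(x_i)-F(y_i)\big)=0.
\end{equation}
In view of \eqref{e:SG}, it remains to show that this number is $\lesssim N^k$.

\medskip\noindent\emph{Step 3: clustering.}
Fix such a tuple. Given a partition $\mathcal Q$ of $[k]$, define for each part $Q$
\[ \gamma_Q=\prod_{i\in Q}\alpha_i,\qquad\lambda_Q=\phi(x_{\min Q}), \]
and let $H$ be the power of two with $H\leq\max_Qh(\gamma_Q)<2H$. Start from the partition into singletons. If the current partition has $j$ parts, and two of them satisfy $|\lambda_Q-\lambda_{Q'}|<H^{-C_j}$, merge these two and recompute $H$. Stop when this is impossible.

From now on $\mathcal Q$, $j$ and $H$ refer to the final partition, in which the $\lambda_Q$ differ pairwise by at least $H^{-C_j}$. Each earlier partition had more than $j$ parts. Its parameter was $\gg H^{1/k}$, since each final $\gamma_Q$ is a product of at most $k$ earlier ones. Hence $\phi(x_i)=\lambda_Q+O(H^{-C_{j+1}/k})$ for $i\in Q$. Also $H\leq(2q)^k$, so both $\omega$ and $q^{-C}$ are $O(\delta)$, where $\delta:=H^{-C/k}$. By \eqref{e:logform} and \eqref{e:tuple},
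\begin{equation}\label{e:cluster}
\sum_Q\lambda_Q\log\gamma_Q+\beta\ll H^{-C'(j,C_j)-1},\qquad\beta:=\sum_i\big(\psi(x_i)-\psi(y_i)\big).
\end{equation}

There are few possibilities for the coefficients here, by the argument behind Yomdin's quantitative Sard theorem \cite{Yomdin}. Indeed, every $x_i$ and $y_i$ satisfies $\phi'\ll\delta$. On each interval of length $\delta^{1/r_0}$, the function $\phi'$ is within $O(\delta)$ of a polynomial of degree less than $r_0$. So these points lie in $O(\delta^{-1/r_0})$ intervals, depending only on $F$ and $H$, on which $\phi'\ll\delta$. On each of these, $\phi$ and $\psi$ vary by $O(\delta)$.

Fix $\mathcal Q$ and $H$, and then fix the intervals containing the $x_i$ and $y_i$. The latter can be done in $O(\delta^{-2k/r_0})=O(H^{\theta/4})$ ways. All remaining tuples satisfy \eqref{e:cluster} with the coefficients $\lambda_Q$ and $\beta$ of any one of them. Lemma \ref{l:log} therefore gives
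\begin{equation}\label{e:gsum}
\sum\prod_{Q\in\mathcal Q}\frac1{h(\gamma_Q)}\ll H^{\theta/4-\theta},
\end{equation}
where the sum is over the distinct vectors $(\gamma_Q)$ that occur with the given $\mathcal Q$ and $H$. For bounded $H$ this is trivial.

\medskip\noindent\emph{Step 4: counting.}
Suppose that $|Q|=l$ and that $\gamma_Q=u/v$ is given in lowest terms. The numerators of the $\alpha_i$, $i\in Q$, have product $uw$ and their denominators have product $vw$, for some integer $w\leq(2q)^l/h(\gamma_Q)$. With $d_l$ the $l$-fold divisor function, the number of choices for these slopes is at most
\[ d_l(u)d_l(v)\sum_wd_l(w)^2\lesssim H^{\theta/4k}q^l/h(\gamma_Q). \]
By \eqref{e:space}, each slope belongs to $O(N/q)$ triples. So $\lesssim N^kH^{\theta/4}\prod_Qh(\gamma_Q)^{-1}$ tuples have a given vector $(\gamma_Q)$. By \eqref{e:gsum}, the total number of tuples is $\lesssim N^k\sum_{\mathcal Q}\sum_HH^{-\theta/2}\ll N^k$.
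\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Since $\|S\|_{2k}$ increases with $k$, we may assume that $k$ is even. Take $t$ from Proposition \ref{p:reg} and put $s=t+1$. Let $A=a([N])$ be $s$-convex. For $1\leq D\leq s$, the sequence $\Delta^Da$ is monotone, nonzero and of constant sign. Applying Lemma \ref{l:dec} for $D=1,\dots,s$ in turn, we get
\[ \|S_A\|_{2k}^2\lesssim\sum_J\|S_{a(J)}\|_{2k}^2, \]
where the intervals $J$ partition $[N]$, and each $\Delta^Da$ varies by a factor of at most $2$ on each $J$.

Unless $J$ has bounded length, Lemma \ref{l:extend} extends $a|_J$ to a $t$-regular function on the convex hull of $J$. Apart from $O(1)$ points, $J$ is a union of $O(\log N)$ intervals whose concentric triples lie in this hull. Proposition \ref{p:reg} applies to each of them after rescaling. So $\|S_{a(J)}\|_{2k}^2\lesssim|J|$, and summing over $J$ gives $\|S_A\|_{2k}^2\lesssim N$.
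\end{proof}

\section{Proof of Theorem \ref{th:near}}\label{s:near}

We prove a weak-type estimate by induction on $s$. As in \cite{BHR}, the induction passes from $f$ to its short differences. Following \cite{CDW}, we measure blocks by counting points and use $L^2$ orthogonality. The remaining ingredients are the bilinear reduction of Bourgain and Guth \cite{BGuth} and a square function argument in the spirit of \cite{GMW}.

\begin{prop}\label{p:weak}
Let $B_0\subset\R$ be finite and $M=|B_0+B_0-B_0|$. Let $s\geq0$ and $k_s=2^{s+1}-1$. If $B\subset B_0$ has $n$ elements and $f$ is $s$-convex on an interval containing $B$, then for all $\lambda>0$,
\[ \big|\{\xi:|S_{f(B)}(\xi)|>\lambda\}\big|\ll_sM^{k_s-s-1}(n/\lambda^2)^{k_s}. \]
\end{prop}

\begin{proof}
For $s=0$ this is Parseval's identity and Chebyshev's inequality. Let $s\geq1$ and $m=2k_{s-1}=k_s-1\geq2$. We use the norm
\[ \|u\|_*=\sup_U|U|^{1/m-1}\int_U|u|, \]
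which is equivalent to the weak $L^m$ quasinorm. We may assume that $L:=\lfloor\lambda^2/(7200n)\rfloor\geq1$, since otherwise the claim is trivial.

Cut the line into $L$ intervals with at most $\lceil n/L\rceil$ points of $B$ each. Cut it also into $L$ intervals with at most $\lceil M/L\rceil$ points of $B_0+B_0-B_0$ each. The common refinement divides $B$ into at most $2L$ \emph{blocks}. If $b<b'$ are in one block, then $(b,b']$ contains at most $M/L$ points of $B_0+B_0-B_0$. It contains $b+h$ for every $h\in B_0-B_0$ with $0<h\leq b'-b$. So, as observed in \cite{BHR}, $b'-b$ is among the $M/L$ smallest positive elements of $B_0-B_0$.

For a family $\tau$ of blocks, with $n_\tau$ points in all, put
\[ S_\tau=\sum_{I\in\tau}S_{f(I)},\qquad g_\tau=\sum_{I\in\tau}|S_{f(I)}|^2=n_\tau+2\,\mathrm{Re}\sum_{h>0}S_{\Delta_hf(B_h)}. \]
Here $B_h$ is the set of $b$ for which $b$ and $b+h$ lie in the same block of $\tau$. At most $M/L$ of the sets $B_h$ are nonempty, and $\sum_h|B_h|\leq n_\tau n/L$. The induction hypothesis gives $\|S_{\Delta_hf(B_h)}\|_*\ll M^{1/2-s/m}|B_h|^{1/2}$. By Cauchy--Schwarz,
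\begin{equation}\label{e:sq}
\|g_\tau-n_\tau\|_*\ll W_\tau:=W(n_\tau/n)^{1/2},\qquad W:=M^{1-s/m}n/L.
\end{equation}

Enclose the sets $f(I)$ in disjoint closed intervals of positive length, and list the blocks in increasing order of these lengths. Repeated bisection of the list produces a binary tree of families. Put $\lambda_j=2^{-j/8}\lambda/30$, so that $\sum_j\lambda_j\leq\lambda/2$. If $|S_{f(B)}(\xi)|>\lambda$, follow the child with the larger sum down the tree. Either we meet a node of depth $j$ both of whose children have sums of size at least $\lambda_j$, or we reach a block $I$ with $|S_{f(I)}(\xi)|\geq\lambda/2$. By \eqref{e:sq} for the root, the second case occurs on a set of measure $\ll(W/\lambda^2)^m\leq(n/\lambda^2)(W/n)^m$.

Now fix a node $\tau$ of depth $j$, with children $\tau_1,\tau_2$ in that order, and let $U$ be the set where $|S_{\tau_1}|,|S_{\tau_2}|\geq\lambda_j$. Let $\ell$ be the greatest length occurring in $\tau_1$. Put $U^+=U+[-1/2\ell,1/2\ell]$, and define
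\[ \mathcal Au(\xi)=\int_\R u(\xi+y)\frac{\ell\,dy}{\pi(1+\ell^2y^2)}. \]
As an average of translations, $\mathcal A$ does not increase $\|\cdot\|_*$.

The node $\tau$ has at most $4L2^{-j}$ blocks. So on $U$, Cauchy--Schwarz gives
\[ g_{\tau_1}-n_{\tau_1}\geq V_j:=2^{3j/4}n. \]
The function on the left has frequencies in $[-\ell,\ell]$, so it is reproduced by convolution with a Schwartz kernel at scale $1/\ell$. It follows that $\mathcal A|g_{\tau_1}-n_{\tau_1}|\gg V_j$ on $U^+$. By \eqref{e:sq}, $|U^+|\ll(W_\tau/V_j)^m$.

The intervals belonging to $\tau_2$ have length at least $\ell$. Taking them alternately by position, we split $\tau_2$ into two families, in each of which the frequencies of different blocks are more than $\ell$ apart. Integration against the Fej\'er kernel with Fourier support $[-\ell,\ell]$ then shows that
\[ \ell\int_{|y|\leq1/2\ell}|S_{\tau_2}(\xi+y)|^2\,dy\ll\mathcal Ag_{\tau_2}(\xi). \]
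Integrating this over $U^+$ and using \eqref{e:sq} once more,
\[ \lambda_j^2|U|\ll\int_{U^+}\mathcal Ag_{\tau_2}\ll n|U^+|+W_\tau|U^+|^{1-1/m}\ll V_j^{1-m}W_\tau^m. \]

Since $m\geq2$, the sum of $W_\tau^m$ over the nodes of a given depth is at most $W^m$. The total measure is therefore
\[ \ll\frac n{\lambda^2}\Big(\frac Wn\Big)^m\sum_{j\geq0}2^{j/4-3j/4}\ll\frac n{\lambda^2}M^{m-s}L^{-m}\ll M^{k_s-s-1}\Big(\frac n{\lambda^2}\Big)^{k_s}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:near}]
Take $B_0=B$, so that $M=KN$. An $s$-convex function is also $(s-1)$-convex, so
\[ \big|\{|S_{f(B)}|>\lambda\}\big|\ll\min\Big(M^{-s}(MN/\lambda^2)^{k_{s-1}},\ M^{-s-1}(MN/\lambda^2)^{k_s}\Big). \]
We integrate against $\lambda^{2k-1}d\lambda$ over $1\leq\lambda\leq N$, smaller $\lambda$ contributing $O(1)$. For $k>k_s$ the second bound gives \eqref{e:near}, and for $k=k_s$ it gives an extra logarithm. For $k_{s-1}<k<k_s$ the integral is dominated by the value $\lambda^2=NM^{1-2^{-s}}$ at which the two bounds agree. This gives $(MN)^kM^{-\sigma}$, which is \eqref{e:mid}.

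The argument uses only that the iterated differences of $f$ of order at most $s$ are strictly monotone. It therefore applies to $s$-convex sequences as well, with $B_0=[N]$.
\end{proof}

\section{Applications to convex sumsets}\label{s:app}

By Cauchy--Schwarz, $|A_1\pm\dots\pm A_k|\geq\prod_i|A_i|^2/T(A_1,\dots,A_k)$. This gives the following consequence of Theorem \ref{th:main}.

\begin{cor}
If $A_1,\dots,A_k$ are $s(k)$-convex sets of size $N$, then for any choice of signs,
\[ |A_1\pm\dots\pm A_k|\gtrsim N^k. \]
\end{cor}

Erd\H os conjectured that $|A\pm A|\gg_\epsilon N^{2-\epsilon}$ for every convex set $A$. The exponents obtained in \cite{CDW} are $8/5$ for sums and $5/3$ for differences. The case $k=2$ of the corollary proves the conjecture for all $s(2)$-convex sets.

Theorem \ref{th:main} also applies to equal sums of like polynomials, which Browning \cite{Browning} studied for $k=2$ and $k=3$.

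\begin{cor}
The number of solutions in $[N]$ to
\[ P(x_1)+\dots+P(x_k)=P(y_1)+\dots+P(y_k) \]
is $\lesssim N^k$ in each of the following cases.
\begin{enumerate}
\item $P$ is a real polynomial of degree $d>s(k)$. The constants depend only on $k$ and $d$.
\item $P(x)=\lfloor x^c\rfloor$ with $c>s(k)+1$. The constants depend only on $k$ and $c$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $s=s(k)$. In the first case, the zeros of $P',\dots,P^{(s+1)}$ cut $[N]$ into $O(1)$ intervals on which $P$ is $s$-convex. In the second, $\Delta^jP(x)>0$ for $1\leq j\leq s+1$ once $x$ is large in terms of $c$. In both cases the claim follows from Theorem \ref{th:main} and the triangle inequality in $L^{2k}$.
\end{proof}

\end{document}
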